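# Persistence of dispersive shocks under non-integrable perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a view to a theory of dispersive shocks that does not require integrability, we prove that the small dispersion limit of the Korteweg–de Vries equation is structurally stable, for all times and all data bounded in $L^2$. A perturbation that tends to zero, however slowly and whatever its structure, changes neither the weak limit nor the modulated wavetrains that form after breaking. As a consequence, weak dispersive shocks of general Hamiltonian systems of Korteweg type follow the Lax–Levermore and Whitham descriptions over a number of oscillations that grows like a negative power of their amplitude. For the Korteweg–de Vries–Burgers equation we obtain the optimal condition on the viscosity under which these descriptions survive.

## 1 Introduction

We are interested in what remains of the theory of dispersive shocks when the underlying equation is not integrable. We first recall the equations at stake and what is known about them, then describe our results.

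### Hamiltonian systems of Korteweg type

Benzoni-Gavage, Mietka and Rodrigues [BGMR21] study systems
$$\partial_t\mathbf U=\partial_x(\mathbf B\,\delta\mathcal H[\mathbf U]),\qquad \mathcal H=\mathcal H_0(\mathbf U)+\tfrac12\kappa(U_1)(\partial_xU_1)^2, \tag{1}$$
of one or two equations. The class contains quasilinear Korteweg–de Vries (KdV) equations, Euler–Korteweg systems, and nonlinear Schrödinger equations in hydrodynamic form. They analyze the modulation equations of (1), as a step towards a rigorous theory of its dispersive shocks. They also point out that every complete analysis of a small dispersion limit concerns an integrable equation.

### Small dispersion limit

The reference case is $F=0$ in
$$\partial_tv+v\,\partial_xv+\varepsilon^2\partial_x^3v=F. \tag{2}$$
Gurevich and Pitaevskii [GP73] predicted that, as $\varepsilon\to0$, a shock is replaced by an expanding wavetrain of wavelength $O(\varepsilon)$, governed by Whitham's equations. For classes of single-hump data, the weak limit was determined by Lax and Levermore [LL83] and Venakides [Ven85]. The oscillations were described in [Ven90, DVZ97]. They are modulated finite-gap waves whose band edges solve the equations of [FFM80].

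These analyses use the exact evolution of scattering data, including norming constants of size $e^{\pm c/\varepsilon}$, and do not say what a small $F$ does. Energy estimates do not help. After breaking $\partial_xv$ is of size $1/\varepsilon$, so Grönwall's lemma only controls perturbations of size $e^{-C/\varepsilon}$.

### Beyond integrability

To our knowledge, results on non-integrable versions of (2) are of the following kinds.

- Before breaking, the limit is the smooth dispersionless solution [MR13, LWZ26].
- Small waves of amplitude $\eta$ are approximated by KdV on the time scale $\eta^{-3/2}$, up to a logarithm [BGSS09, CR10, BGC18]. This allows logarithmically many oscillations.
- At fixed $\varepsilon$ there are averaging theorems for perturbed KdV equations, see [HK14].
- When $F=\nu\partial_x^2v$ and $\nu\gtrsim\varepsilon$, the limit solves the inviscid Burgers equation [Sch82]. Oscillatory traveling fronts are studied in [PR07, CEKS26].
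- Perturbed modulation equations have been derived formally [GP87, AKN87, Kam04]. They suggest that viscosity acts on a dispersive shock when $\nu\sim\varepsilon^2$.

### Stability of dispersive shocks

We prove that the small dispersion limit of (2) depends continuously on $F$ and on the datum, **uniformly with respect to $\varepsilon$**.

- Theorem 1: if $F\to0$ in $L^1_tL^2_x$, or in a weaker norm, then the weak limit is that of KdV. No rate and no structure are required of $F$.
- Theorem 2: wherever KdV produces a modulated wavetrain, the perturbed equation produces the same one, up to phase shifts.
- Theorem 3: this applies to every system (1) near a genuinely nonlinear state, for shocks of amplitude $\eta$ with up to $\eta^{-1/9}$ oscillations.
- Theorem 4: it applies to $F=\nu\partial_x^2v$ when $\nu=o(\varepsilon^2)$, and this condition is optimal.

We do not control phases, and we obtain no rate of convergence. The limit $\varepsilon\to0$ for a non-integrable system (1) at *fixed* amplitude remains open.

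The proof uses no scattering data. With $v$ we associate two functions of $(t,x)$ and of a complex spectral parameter $z$. They are primitives in $x$ of a local Lyapunov exponent and of a local density of states. Both are monotone in $x$, and an exact identity shows that their Jacobian in $(t,x)$ is small when $z$ is near the real axis. The monotone curve that they trace in the plane is therefore almost independent of time. For two solutions with the same datum, this makes the square of the difference of the first functions subharmonic in the whole $z$-plane, and Liouville's theorem concludes.

Several ingredients come from earlier work. Weyl and Green functions are used as conserved densities in [JM82, KV19]. The Jacobian identity is a microscopic form of the relation behind El's kinetic equation [El03], and the invariant curve is akin to the change of variables of [DSY18]. Our limiting problem is related to the variational problem of [LL83]. Theorem 2 uses an identity of Kotani [Kot84]. The a priori bounds for (1) follow the use of energy and impulse in [CR10].

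Section 2 states the stability theorems. Section 3 introduces the spectral variables, and Section 4 contains the stability proofs. Non-integrable equations are treated in Section 5.

**Notation.** We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$, $H^\infty=\bigcap_sH^s(\mathbb R)$, and $h=\sqrt6\,\varepsilon\le1$. The index of sequences is often omitted.

## 2 General framework

### 2.1 Approximate solutions

We measure perturbations by $\|F\|_\varepsilon:=\|(1-h^2\partial_x^2)^{-1/2}F\|$. Thus $\|F_0+h\partial_xF_1\|_\varepsilon\le\|F_0\|+\|F_1\|$. Conversely, taking $F_0=(1-h^2\partial_x^2)^{-1}F$ and $F_1=-h\partial_xF_0$ gives
$$F=F_0+h\partial_xF_1,\qquad \|F_0\|^2+\|F_1\|^2=\|F\|_\varepsilon^2 .$$

**Assumption 1.** *Let $T,M>0$ and $\varepsilon_j\to0$. The real functions $v_j,\tilde v_j\in C^1([0,T];H^\infty)$ solve (2) with $\varepsilon=\varepsilon_j$ and right-hand sides $F_j,\tilde F_j$. They satisfy $\|v_j(t)\|,\|\tilde v_j(t)\|\le M$ and*
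$$\|v_j(0)-\tilde v_j(0)\|+\int_0^T\big(\|F_j\|_{\varepsilon_j}+\|\tilde F_j\|_{\varepsilon_j}\big)\,dt\longrightarrow0 .$$

Smoothness is only qualitative: no derivative is assumed to be bounded with respect to $j$.

**Theorem 1.** *Under Assumption 1, for every $\theta\in L^2(\mathbb R)$,*
$$\sup_{0\le t\le T}\Big|\int(v_j-\tilde v_j)(t,x)\,\theta(x)\,dx\Big|\longrightarrow0 .$$

**Remark 1.** Since the sequences are arbitrary, this is an equicontinuity statement. Take for instance $F=\alpha(p-qv)$ with smooth $p(t,x)\in L^1_tL^2_x$ and $q(t,x)\in L^\infty$, which models topography and friction. For a small *fixed* $\alpha$, the solution is weakly close to the KdV solution for all small $\varepsilon$ at once.

### 2.2 Modulated wavetrains

Oscillations are seen on the blown-up profiles
$$W_j^{t,x}(\xi):=v_j(t,x+h_j\xi).$$
We compare profiles with a distance that metrizes convergence in $H^{-1}_{\rm loc}(\mathbb R)$.

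A *finite-gap set* $\Sigma\subset\mathbb R$ is a disjoint union of finitely many nondegenerate compact intervals and of a half-line $[E,\infty)$. Let $\mathcal T(\Sigma)$ be the compact torus of finite-gap potentials $W$ for which $-\partial_\xi^2-W$ has spectrum $\Sigma$. With no gap it consists of one constant. For $\Sigma=[-r_1,-r_2]\cup[-r_3,\infty)$ it consists of the translates of the cnoidal wave
$$r_2+r_3-r_1+2(r_1-r_3)\,\mathrm{dn}^2\big(\sqrt{r_1-r_3}\,\xi\big),$$
with squared modulus $(r_2-r_3)/(r_1-r_3)$. The $r_i$ are Whitham's Riemann invariants.

Let $\Sigma(t,x)$ be a measurable family of finite-gap sets on $O\subset(0,T)\times\mathbb R$. We say that $(v_j)$ is **$\Sigma$-modulated on $O$** if $\operatorname{dist}\big(W_j^{t,x},\mathcal T(\Sigma(t,x))\big)\to0$ locally in measure on $O$. This is the leading order of the modulation ansatz, with the phases left free.

**Theorem 2.** *Under Assumption 1, if $(\tilde v_j)$ is $\Sigma$-modulated on $O$, then so is $(v_j)$.*

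Taking $\tilde F_j=0$, the known descriptions of the KdV limit carry over to $v_j$. The proofs below do not use these descriptions.

## 3 Spectral variables

### 3.1 Weyl functions

Let $z=\lambda+i\sigma$ with $\sigma>0$, and let $k=\sqrt z$ lie in the first quadrant. Let $\psi$ and $\psi_-$ be the solutions of $-h^2\psi_{xx}-v\psi=z\psi$ that are square integrable at $+\infty$ and $-\infty$ respectively. The Weyl functions $m=h\psi_x/\psi$ and $m_-=-h\partial_x\psi_-/\psi_-$ are *Herglotz* functions of $z$, that is, analytic with positive imaginary part. We have
$$hm_x=-v-z-m^2,\qquad |\psi|^2\operatorname{Im}m=\frac\sigma h\int_x^\infty|\psi|^2, \tag{3}$$
and $-m_-$ solves the same Riccati equation. We set
$$g=-\frac1{m+m_-},\qquad g^\sharp=m+gm^2=\frac{mm_-}{m+m_-},\qquad \gamma=\frac\sigma{2\operatorname{Im}m},\qquad\gamma_-=\frac\sigma{2\operatorname{Im}m_-}.$$
Both $g$ and $g^\sharp$ are Herglotz functions, and
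$$|g|\le\frac{2\gamma}\sigma,\qquad|g^\sharp|\le\frac{2\gamma|m|^2}\sigma,\qquad hg_x=1+2mg,\qquad(hg_x)^2=1+4gg^\sharp . \tag{4}$$

Any Herglotz function $f$ satisfies $|f'|\le\operatorname{Im}f/\sigma$. By the Nevanlinna representation, for a bounded interval $I$ and $\sigma\le1$,
$$\int_I\operatorname{Im}f(\lambda+i\sigma)\,d\lambda\le C_I|f(i)|,\qquad\int_I|f(\lambda+i\sigma)|\,d\lambda\le C_I|f(i)|\log\frac2\sigma . \tag{5}$$

Pointwise bounds will involve the maximal function
$$A(t,x)=\sup_{s>0}\frac1s\int_{x-s}^{x+s}|v(t,\cdot)|,$$
which satisfies $|v|\le A$ and $\|A(t)\|\le CM$. We put $\Lambda=1+|z|+A$ and
$$\mathcal S=\{|z|\ge1,\ \pi/8\le\arg z\le7\pi/8\}.$$

**Lemma 1.** *The following estimates are uniform in $v$, $h$ and $x$. The first three also hold for $m_-$, $\gamma_-$.*

1. *$\gamma\le C\Lambda^{1/2}$ and $\gamma|m|^2\le C\Lambda^{3/2}$. The same holds with $\Lambda$ replaced by $1+|z|+(M^2/h)^{2/3}$.*
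2. *For $z\in\mathcal S$, the quotient $\rho=(m-ik)/(m+ik)$ satisfies $|\rho|\le CA/|z|$.*
3. *If $I\subset(0,\infty)$ is compact, $\lambda\in I$ and $\sigma+A$ is small enough, then $\gamma(1+|m|^2)\le C_I(\sigma+A)$.*
4. *If $I\subset(-\infty,0)$ is compact, then $\int_I\operatorname{Im}(g+g^\sharp)\,d\lambda\to0$ as $\sigma+A\to0$.*

*Proof.* We work with $W(\xi)=v(t,x+h\xi)$ and normalize $\psi(0)=1$. Then $\psi'(0)=m$ and $1/(2\gamma)=\int_0^\infty|\psi|^2d\xi$. Moreover $\int_0^\ell|W|\le\min(A\ell,M\sqrt{\ell/h})$.

1. Take $\ell=c_0\Lambda^{-1/2}$, with either choice of $\Lambda$ and $c_0$ small. Then $\ell\int_0^\ell|W+z|$ is small. On $[0,\ell]$, $\psi$ therefore differs from $1+m\xi$ by a small multiple of $1+\ell|m|$. Hence $\int_0^\ell|\psi|^2\ge c\,\ell(1+\ell^2|m|^2)$.

2. On $\mathcal S$ we have $|m+ik|\ge\operatorname{Re}k\ge c|k|$ and $\operatorname{Im}k\ge c|k|$. In particular $\rho$ is bounded. By (3), $\rho'=-2ik\rho-2ikW/(m+ik)^2$. Integrating from $+\infty$,
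$$|\rho(0)|\le\frac C{|k|}\int_0^\infty e^{-c|k|\xi}|W|\,d\xi\le\frac{CA}{|z|}.$$

3. Take $\ell=c_0/(\sigma+A)\ge1$, so that $\int_0^\ell|W+i\sigma|\le c_0$. By variation of constants, $\psi$ differs on $[0,\ell]$ from $\cos(\sqrt\lambda\xi)+m\sin(\sqrt\lambda\xi)/\sqrt\lambda$ by at most $Cc_0(1+|m|)$. For $c_0$ small, $\int_0^\ell|\psi|^2\ge c\,\ell(1+|m|^2)$.

4. Consider any sequence along which $\sigma+A\to0$. By item 2 and Vitali's theorem, the Herglotz functions $(g+g^\sharp)(\cdot+i\sigma)$ converge to $i/(2k)+ik/2$. Their measures $\pi^{-1}\operatorname{Im}(g+g^\sharp)(\lambda+i\sigma)\,d\lambda$ converge vaguely to that of the limit, which is carried by $[0,\infty)$. ∎

By the second part of item 1, for $z$ in a compact subset of the upper half-plane,
$$\log\operatorname{Im}m,\quad\log\operatorname{Im}m_-,\quad\log|g|,\quad\log|m+ik|\quad\text{are uniformly }O(\log(2/h)). \tag{6}$$

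### 3.2 Two potentials and their Jacobian

For each fixed $v\in H^\infty$, item 1 shows that $m$ is bounded and that $\gamma$ is bounded below. So $\psi$ decays exponentially. The variation of $m$ in a bounded direction $G$ is
$$\mathcal M[G]=\frac1h\int_x^\infty G\,\frac{\psi^2}{\psi(x)^2},$$
the only bounded solution of $h\mathcal M_x+2m\mathcal M=-G$. We define $\mathcal M_-$ likewise for $m_-$. Note that $\partial_zm=\mathcal M[1]$. By (4),
$$\partial_x\big(hg\,\mathcal M[G]\big)=\mathcal M[G]-Gg. \tag{7}$$

Let $a=(v-2z)/3$ and $Q=hv_x/6-am$. From (3),
$$hQ_x+2mQ=\varepsilon^2v_{xx}+a(v+z-m^2). \tag{8}$$
Differentiating (8) gives $hQ_{xx}+2mQ_x=vv_x+\varepsilon^2v_{xxx}$. The same computation applies to $-m_-$. Therefore
$$m_t=Q_x+\mathcal M[F],\qquad g_t=a_xg-ag_x+g^2(\mathcal M[F]+\mathcal M_-[F]). \tag{9}$$

Let $E=hF_1g+\int_0^x(F_0g-F_1hg_x)$, so that $E_x=Fg$. By (7) and (9), there is a unique function $S(t,x;z)$, analytic in $z$, with
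$$S_x=m,\qquad S_t=Q+E+hg\,\mathcal M[F],\qquad S(0,0;z)=0 .$$
The two potentials are
$$\Gamma=\operatorname{Re}S+\frac h2\log\operatorname{Im}m,\qquad N=\operatorname{Im}\big(\partial_zS-hg\,\partial_zm\big).$$
We have $|g\,\partial_zm|\le1/\sigma$. Together with (6), this gives, locally uniformly in $z$,
$$\Gamma-\operatorname{Re}S\to0,\qquad N+\partial_\sigma\operatorname{Re}S\to0\qquad(h\to0). \tag{10}$$

**Proposition 1.** *Let $\vartheta=\frac13(v+4\lambda+2|m|^2)$ and $\mathcal N=\frac13\operatorname{Im}\big((v+4z)g+2g^\sharp\big)$. Then*
$$\Gamma_x=-\gamma<0,\qquad\Gamma_t=-\gamma\vartheta+e_\Gamma,\qquad N_x=\operatorname{Im}g>0,\qquad N_t=\mathcal N+e_N, \tag{11}$$
*and*
$$\gamma\,(\mathcal N-\vartheta\operatorname{Im}g)=\frac\sigma3\operatorname{Re}(4\gamma g+hg_x). \tag{12}$$
*For $|x|\le X$ and $z$ in a compact set, with $C$ depending only on $X$, $M$ and that set,*
$$|e_\Gamma|+|e_N|\le C\big(\|F(t)\|_\varepsilon+(1+A)^{1/2}|F_1|\big). \tag{13}$$

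*Proof.* The $x$-derivatives follow from (3) and from (7) with $G=1$.

*Terms without $F$.* By (8), their contribution to $\Gamma_t$ is
$$\operatorname{Re}Q+\frac{h\operatorname{Im}Q_x}{2\operatorname{Im}m}=\frac{\operatorname{Im}\big(a(v+z)\big)+|m|^2\operatorname{Im}a}{2\operatorname{Im}m}=-\gamma\vartheta .$$
Write $m_1=\partial_zm$. By (9) and (7), their contribution to $\partial_t(hgm_1)$ is
$$-a\,\partial_x(hgm_1)+\tfrac23g\,hm_x=-a(m_1-g)-\tfrac23g(v+z+m^2).$$
Subtracting this from $\partial_zQ=\frac23m-am_1$ gives $\frac13\big((v+4z)g+2g^\sharp\big)$, whose imaginary part is $\mathcal N$. Next,
$$\tfrac13\big((v+4z)g+2g^\sharp\big)-\vartheta g=\tfrac43i\sigma g+\tfrac23m\,(1+2ig\operatorname{Im}m).$$
The imaginary part is $\frac43\sigma\operatorname{Re}g+\frac23\operatorname{Im}m\,\operatorname{Re}(1+2mg)$. By (4), this proves (12).

*Terms with $F$.* They are
$$e_\Gamma=\operatorname{Re}\big(E+hg\mathcal M[F]\big)+\frac{h\operatorname{Im}\mathcal M[F]}{2\operatorname{Im}m},$$
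$$e_N=\operatorname{Im}\Big(\partial_zE+h\,\partial_zg\,\mathcal M[F]-hg^2m_1\big(\mathcal M[F]+\mathcal M_-[F]\big)\Big).$$
By (4) and Lemma 1, $|g|\le C(1+A)^{1/2}$ and $|hg_x|\le C(1+A)$. So $E$ obeys the bound (13), and so does $\partial_zE$ by Cauchy's formula.

We have $|g|\le1/(\operatorname{Im}m+\operatorname{Im}m_-)$, $|m_1|\le\operatorname{Im}m/\sigma$ and $|\partial_zg|\le|g|/\sigma$. It thus remains to bound $h|\mathcal M[F]|/\operatorname{Im}m$; the case of $\mathcal M_-$ is symmetric. An integration by parts gives
$$h\mathcal M[F]=-hF_1(x)+\int_x^\infty(F_0-2mF_1)\frac{\psi^2}{\psi(x)^2}.$$
By (3), $|\psi|^2\operatorname{Im}m$ has logarithmic derivative $-2\gamma/h$. Hence
$$\frac{h|\mathcal M[F]|}{\operatorname{Im}m}\le\frac2\sigma\Big(h\gamma|F_1|+\int_x^\infty(|F_0|+2|m||F_1|)\,\gamma\,e^{-\frac2h\int_x^y\gamma}\,dy\Big).$$
Lemma 1 gives $\gamma^2(1+|m|^2)\le C(\gamma+A^2)$, as one sees by separating the cases $A\le1$ and $A>1$. By the Cauchy–Schwarz inequality, the integral is at most $C\|F\|_\varepsilon(h+M^2)^{1/2}$. ∎

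Under Assumption 1, (13) implies that, locally uniformly in $z$,
$$\int_0^T\!\!\int_{-X}^X(1+A)^{1/2}\big(|e_\Gamma|+|e_N|\big)\,dx\,dt\longrightarrow0 . \tag{14}$$
The remaining terms in (11) satisfy bounds that are uniform up to the real axis.

**Lemma 2.** *We have $\gamma|\vartheta|\le C(1+|z|+A)^{3/2}$. Let $I\subset\mathbb R\setminus\{0\}$ be a compact interval and $\sigma\le1$. Then*
$$\int_I(\operatorname{Im}g+|\mathcal N|)\,d\lambda\le C_I(1+A)^{3/2},\qquad\int_I\gamma\,|\mathcal N-\vartheta\operatorname{Im}g|\,d\lambda\le C_I(1+A)\,\sigma\log\frac2\sigma . \tag{15}$$
*For every $\beta>0$ there is $C_\beta$ such that, for all small enough $\sigma$,*
$$\sup_I\gamma|\vartheta|\le\beta+C_\beta A^2\ \text{ if }I\subset(0,\infty),\qquad\int_I|\mathcal N|\,d\lambda\le\beta+C_\beta A^2\ \text{ if }I\subset(-\infty,0). \tag{16}$$

*Proof.* The first bound follows from Lemma 1. At $z=i$ we have $|g|\le C(1+A)^{1/2}$ and $|g^\sharp|\le C(1+A)^{3/2}$. Moreover
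$$|\mathcal N|\le C(1+A)\operatorname{Im}g+C\sigma|g|+\operatorname{Im}g^\sharp,\qquad|hg_x|\le1+(1+A)^{1/2}|g|+(1+A)^{-1/2}|g^\sharp| .$$
So (15) follows from (5) and (12). For (16), use items 3 and 4 of Lemma 1 where $A$ is below a small threshold, and the bounds just proved elsewhere. ∎

## 4 Stability of the limit

We may assume that $v_j(0)=\tilde v_j(0)$. Indeed, add $\chi(t/\tau_j)(\tilde v_j(0)-v_j(0))$ to $v_j$, where $\chi$ is a cutoff with $\chi(0)=1$. If $\tau_j$ is small enough, this changes $F_j$ by $o(1)$ in $L^1_tL^2_x$, and $v_j$ by $o(1)$ in $L^\infty_tL^2_x$.

It suffices to prove the theorems along a subsequence of any given subsequence. By (2), we may thus assume that $v_j(t)\rightharpoonup v^\infty(t)$ and $\tilde v_j(t)\rightharpoonup\tilde v^\infty(t)$ in $L^2$, uniformly in $t$. Tildes denote the quantities attached to $\tilde v_j$.

### 4.1 The limiting potential

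For any $C^1$ function $G$ and any interval $K$ containing $x$,
$$|G(t,x)-G(s,x)|\le\frac1{|K|}\int_s^t\!\!\int_K|G_t|+\int_K\big(|G_x(t)|+|G_x(s)|\big). \tag{17}$$
By (11), (14) and Lemmas 1 and 2, $\Gamma_x$ is bounded in $L^\infty_tL^4_{\rm loc}$. Also $\Gamma_t$ is bounded in $L^\infty_tL^1_{\rm loc}$, up to a term that is $o(1)$ in $L^1_{\rm loc}$. So $\Gamma$ is locally bounded and asymptotically equicontinuous in $(t,x)$.

Now $\operatorname{Re}S$ is harmonic in $z$. By (10) and Ascoli's theorem, along a subsequence,
$$\Gamma\to\Phi,\qquad N\to-\partial_\sigma\Phi$$
locally uniformly in $(t,x,z)$, with $\Phi$ harmonic in $z$. We define $\tilde\Phi$ likewise and put $D=\Phi-\tilde\Phi$. Then $D=0$ at $t=0$.

**Proposition 2.** *Fix $(t,x)$, and let $I\subset\mathbb R\setminus\{0\}$ be a compact interval.*

1. *$|\Phi|\le C(1+|z|)^{3/2}$ for all $\sigma>0$, and $\int_I|\partial_\sigma\Phi|\,d\lambda\le C_I$ for $\sigma\le1$.*
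2. *For $z\in\mathcal S$ and any $x'$,*
$$\Phi(t,x')-\Phi(t,x)=-(x'-x)\operatorname{Im}k+\frac{\operatorname{Im}k}{2|k|^2}\int_x^{x'}v^\infty(t)+O(|k|^{-3}).$$
3. *$D$ is bounded on $\mathcal S$.*

*Proof.* 1. Apply (17) to $\Gamma$ and $N$, and use Lemmas 1 and 2. At fixed $z$ the errors disappear in the limit, by (14).

2. By (3),
$$\partial_x\big(\operatorname{Re}S+h\log|m+ik|\big)=\operatorname{Re}\Big(ik-\frac v{m+ik}\Big)=\operatorname{Re}\Big(ik-\frac{v(1-\rho)}{2ik}\Big).$$
Conclude with (6) and the bound $\int|v\rho|\le CM^2/|z|$ given by Lemma 1.

3. Let $\varpi(z)$ be the value of $\gamma\vartheta$ for $v=0$ and $m=ik$. Where $A\le c|z|$, Lemma 1 gives $|m-ik|\le CA/|k|$, and hence $|\gamma\vartheta-\varpi|\le C|k|A$. Elsewhere $|\gamma\vartheta-\varpi|\le CA^{3/2}\le CA^2/|k|$.

Let $K=[x,x+|k|^2]$. The mean over $K$ of $|\gamma\vartheta-\tilde\gamma\tilde\vartheta|$ is therefore bounded, uniformly in $z\in\mathcal S$. Integrating in time, so is the mean of $D(t,\cdot)$ over $K$. By item 2 and the Cauchy–Schwarz inequality, the oscillation of $D(t,\cdot)$ on $K$ is at most $C|K|^{1/2}/|k|+C$, which is bounded. ∎

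### 4.2 A monotonicity property

**Lemma 3.** *Let $(p,q)$ and $(\tilde p,\tilde q)$ be $C^1$ maps on $[0,t_*]\times[x_-,x_+]$ that agree at $t=0$, with Jacobians $J$ and $\tilde J$. Assume that $p_x,\tilde p_x<0$ and $q_x,\tilde q_x>0$. Assume also that $p(\cdot,x_\pm)$ and $\tilde p(\cdot,x_\pm)$ stay within $\omega$ of their initial values. Then, at every point $(t_*,x_*)$,*
$$(p-\tilde p)(q-\tilde q)\le\iint(|J|+|\tilde J|)+4\omega\,|q-\tilde q| .$$

*Proof.* Let $s_\pm=p(0,x_\pm)$ and $K=(s_++\omega,s_--\omega)$. For $s\in K$, the level set $\{p=s\}$ is a graph over $[0,t_*]$. Let $\Psi(t,s)$ be the value of $q$ on it. Since $|\Psi_t|=|J/p_x|$,
$$\int_K|\Psi(t_*,s)-\Psi(0,s)|\,ds\le\iint|J| .$$
The same holds for $\tilde\Psi$, and $\tilde\Psi(0,\cdot)=\Psi(0,\cdot)$.

By symmetry we need only consider the case $p>\tilde p$ and $q>\tilde q$ at $(t_*,x_*)$. For $s\in[\tilde p,p]\cap K$, monotonicity gives $\Psi(t_*,s)\ge q$ and $\tilde\Psi(t_*,s)\le\tilde q$. Finally $[\tilde p,p]\subset[s_+-\omega,s_-+\omega]$, so $[\tilde p,p]\setminus K$ has measure at most $4\omega$. ∎

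**Proposition 3.** *For every $(t_*,x_*)$ and every compact interval $I\subset\mathbb R\setminus\{0\}$,*
$$\lim_{\sigma\to0}\int_I\big(-D\,\partial_\sigma D\big)_+(t_*,x_*;\lambda+i\sigma)\,d\lambda=0 .$$

*Proof.* Fix $\beta>0$, $X>|x_*|$ and a small $\sigma$. By Chebyshev's inequality we can choose $x_+\in[X,2X]$ and $x_-\in[-2X,-X]$, depending on $j$, at which
$$\int_0^T(A^2+\tilde A^2)\,dt\le\frac CX,\qquad\int_0^T\big((1+A)^{1/2}|F_1|+(1+\tilde A)^{1/2}|\tilde F_1|\big)\,dt\to0 .$$

For each $\lambda\in I$ we apply Lemma 3. We take $(p,q)=(\Gamma,N)$ if $I\subset(0,\infty)$, and $(p,q)=(-N,-\Gamma)$ if $I\subset(-\infty,0)$.

In both cases (11) gives
$$|J|\le\gamma\,|\mathcal N-\vartheta\operatorname{Im}g|+\gamma|e_N|+|e_\Gamma|\operatorname{Im}g .$$
By (14) and (15),
$$\limsup_j\int_I\iint(|J|+|\tilde J|)\le C_X\,\sigma\log\frac2\sigma .$$

By (13) and (16), we may take $\omega=\omega(\lambda)$ of size at most $C(\beta+C_\beta/X)+o(1)$. This size is measured in $L^\infty(I)$ in the first case and in $L^1(I)$ in the second. By Proposition 2, the limit of $q-\tilde q$ at $(t_*,x_*)$ is bounded in $L^1(I)$ in the first case and in $L^\infty(I)$ in the second. These last bounds do not depend on $\sigma$ or $X$.

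Letting $j\to\infty$, we obtain
$$\int_I(-D\,\partial_\sigma D)_+\,d\lambda\le C_X\,\sigma\log\frac2\sigma+C\Big(\beta+\frac{C_\beta}X\Big).$$
Now let $\sigma\to0$, then $X\to\infty$, then $\beta\to0$. ∎

### 4.3 Proof of Theorem 1

Fix $(t,x)$ and set $P(\lambda+i\sigma)=D(t,x;\lambda+i|\sigma|)^2$ for $\sigma\neq0$. This function is locally bounded on $\mathbb C$, and we claim that it is subharmonic.

By symmetry it suffices to test against functions $\chi\ge0$ in $C_c^\infty(\mathbb C\setminus\{0\})$ that are even in $\sigma$. Green's formula gives
$$\int_{\operatorname{Im}z>\sigma}D^2\Delta\chi=2\int_{\operatorname{Im}z>\sigma}\chi\,|\nabla_zD|^2+\int_{\operatorname{Im}z=\sigma}\big(2\chi D\,\partial_\sigma D-D^2\partial_\sigma\chi\big)\,d\lambda .$$
We have $\partial_\sigma\chi=O(\sigma)$. By Proposition 3, the right-hand side has a nonnegative lower limit as $\sigma\to0$. So $\Delta P\ge0$ on $\mathbb C\setminus\{0\}$. The origin is removable because $P$ is bounded near it. Hence $P$ agrees almost everywhere with a subharmonic function on $\mathbb C$.

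By Proposition 2, $P\le C(1+|z|)^3$, and $P$ is bounded outside two sectors of opening $\pi/4$. The Phragmén–Lindelöf principle applies in such sectors to growth of order less than $4$. So $P$ is bounded on $\mathbb C$, and therefore constant. Thus $D(t,x;z)$ does not depend on $z$.

By item 2 of Proposition 2,
$$D(t,x')-D(t,x)=\frac{\operatorname{Im}k}{2|k|^2}\int_x^{x'}(v^\infty-\tilde v^\infty)(t)+O(|k|^{-3}).$$
Letting $z\to i\infty$ shows first that the left-hand side vanishes, and then that the integral vanishes. Hence
$$\partial_x\Phi=\partial_x\tilde\Phi,\qquad v^\infty=\tilde v^\infty . \tag{18}$$
This proves Theorem 1. ∎

### 4.4 Proof of Theorem 2

We use two classical facts about finite-gap potentials, see [Cra89, SY95].

- Let a potential in the limit point case have spectrum $\Sigma$, and satisfy $m=-\overline{m_-}$ almost everywhere on $\Sigma$. Then it belongs to $\mathcal T(\Sigma)$. Indeed these properties determine the Weyl functions up to the Dirichlet data, and the Weyl functions determine the potential.
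- On $\mathcal T(\Sigma)$, uniformly in the potential, $m$ and $m_-$ extend continuously to the interior of $\Sigma$, where $m=-\overline{m_-}$ and $\operatorname{Im}m>0$. Also $g$ extends continuously, with real values, to $\mathbb R\setminus\Sigma$.

*Young measures.* Let $\mathcal X_K$ be the set of $W$ with $\int_{-\ell}^\ell W^2\le K\ell$ for all $\ell\ge1$. It is compact in $H^{-1}_{\rm loc}$. By the weak type maximal inequality, at each time $W_j^{t,x}\in\mathcal X_K$ except on a set of $x$ of measure at most $CM^2/K$.

Along a subsequence, $W_j^{t,x}$ and $\tilde W_j^{t,x}$ therefore generate Young measures $\mu_{t,x}$ and $\tilde\mu_{t,x}$ on $\bigcup_K\mathcal X_K$. These are invariant under translations of $\xi$, because such translations shift $x$ by $O(h)$. We know that $\tilde\mu_{t,x}$ is carried by $\mathcal T(\Sigma(t,x))$ almost everywhere on $O$. We must prove the same for $\mu_{t,x}$.

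A potential in $\mathcal X_K$ has bounded $L^2$ norm on infinitely many disjoint unit intervals on each side. On each of these, the product of the $L^2$ norms of two solutions with Wronskian $1$ is bounded below. So the potential is in the limit point case. The usual argument with Weyl disks then shows that $m$ and $m_-$, evaluated at $\xi=0$, are continuous on $\mathcal X_K$.

*Two observables.* Consider $\operatorname{Im}g$ and Kotani's quantity
$$\mathfrak d:=\frac{\gamma+\gamma_-}\sigma-2\operatorname{Im}g=\frac12\Big(\frac1{\operatorname{Im}m}+\frac1{\operatorname{Im}m_-}\Big)\frac{|m+\overline{m_-}|^2}{|m+m_-|^2}\ge0 .$$
By Lemma 1, both are bounded in $L^4_{\rm loc}$, locally uniformly in $z$. Their weak limits are therefore their averages for the Young measure.

By (11), $\gamma\rightharpoonup-\partial_x\Phi$ and $\operatorname{Im}g\rightharpoonup-\partial_x\partial_\sigma\Phi$. By (3), (4) and (6),
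$$\gamma-\gamma_-=-h\,\partial_x\log\big(|g|\sqrt{\operatorname{Im}m\operatorname{Im}m_-}\big)\rightharpoonup0 .$$
It follows from (18) that, for almost every $(t,x)$, the functions $\int_I\mathfrak d\,d\lambda$ and $\int_I\operatorname{Im}g\,d\lambda$ have the same averages for $\mu_{t,x}$ and $\tilde\mu_{t,x}$. This holds simultaneously for all rational $\sigma$ and all compact intervals $I$ with rational ends.

*Conclusion.* Fix such a point in $O$ and let $\sigma\to0$. If $I$ lies in the interior of $\Sigma$, the $\tilde\mu$-average of $\int_I\mathfrak d$ tends to zero. For any potential, $m$ and $m_-$ have finite boundary values with nonzero sum at almost every $\lambda$. By Fatou's lemma, $\mu$-almost every $W$ satisfies $m=-\overline{m_-}$ and $\operatorname{Im}m>0$ almost everywhere on $\Sigma$. In particular its spectrum contains $\Sigma$.

If $I\cap\Sigma=\emptyset$, the $\tilde\mu$-average of $\int_I\operatorname{Im}g$ tends to zero. So, for $\mu$-almost every $W$, the measure of the diagonal Green function $g$ at $\xi=0$ is carried by $\Sigma$. By translation invariance this holds at every rational $\xi$. Hence the spectrum is $\Sigma$, and $W\in\mathcal T(\Sigma)$. ∎

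## 5 Non-integrable equations

### 5.1 Hamiltonian systems of Korteweg type

We return to (1), in the setting of [BGMR21]. The functions $f$, $\kappa>0$ and $\tau>0$ are smooth, $b\ne0$, and

- either $\mathbf U=U_1$, $\mathbf B=b$ and $\mathcal H_0=f(U_1)$,
- or $\mathbf U=(U_1,U_2)$, $\mathbf B=\begin{pmatrix}0&b\\b&0\end{pmatrix}$ and $\mathcal H_0=f(U_1)+\frac12\tau(U_1)U_2^2$.

**Assumption 2.** *At the constant state $\mathbf U_*$, the matrix $-\mathbf B\nabla^2\mathcal H_0$ has a simple real eigenvalue $c_*$, with eigenvector $\mathbf r$. The corresponding field is genuinely nonlinear: $f_3:=D^3\mathcal H_0(\mathbf U_*)(\mathbf r,\mathbf r,\mathbf r)\ne0$.*

We normalize $\mathbf r=1$ in the scalar case and $\mathbf r=(1,r_*)$ in the system case. In the latter, simplicity of $c_*$ means that $r_*\ne0$. Thus $q_*:=\mathbf r\cdot\mathbf B^{-1}\mathbf r\neq0$. Let $\kappa_*$ be the value of $\kappa$ at $\mathbf U_*$. For an amplitude $\eta>0$ we introduce the length and time scales
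$$L=\frac{\operatorname{sign}q_*}\varepsilon\sqrt{\frac{\kappa_*}\eta},\qquad\Theta=\frac{q_*L}\eta .$$

**Theorem 3.** *Under Assumption 2, let $\varepsilon_j\to0$ and $\eta_j\le\varepsilon_j^9$. Let $v_{0,j}\in H^\infty$ be such that $\|v_{0,j}\|+\varepsilon_j\|v_{0,j}'\|$ is bounded. Let $\mathbf U_j\in\mathbf U_*+C^1([0,T\Theta_j];H^\infty)$ solve (1) with*
$$\mathbf U_j(0,x)=\mathbf U_*-\frac{\eta_j}{f_3}\,v_{0,j}(x/L_j)\,\mathbf r .$$
*Then*
$$\mathbf U_j(\Theta_jt,\;c_*\Theta_jt+L_jx)=\mathbf U_*-\frac{\eta_j}{f_3}\big(V_j(t,x)\,\mathbf r+o(1)\big)\quad\text{in }L^\infty(0,T;L^2),$$
*where $V_j$ satisfies the conclusions of Theorems 1 and 2 with respect to any sequence $\tilde v_j$ of smooth solutions of (2) with $F=0$ and $\|\tilde v_j(0)-v_{0,j}\|\to0$.*

*In the scalar case with constant $\kappa$, the condition $\eta_j=o(\varepsilon_j^{7/3})$ suffices.*

*Proof.* We treat the system case. For the scalar case, set $w=0$ below.

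*Normal form.* In the frame moving at speed $c_*$, the Hamiltonian density is $\mathcal H+c_*\mathcal Q$, where $\mathcal Q=\frac12\mathbf U\cdot\mathbf B^{-1}\mathbf U$. Write $\mathbf U-\mathbf U_*=(p,r_*p+w)$. The Hessian $\nabla^2\mathcal H_0+c_*\mathbf B^{-1}$ annihilates $\mathbf r$. Up to affine terms, the density is therefore
$$\mathcal E=\tfrac12\kappa\,p_x^2+\tfrac12\tau\,w^2+f_0(p)+f_1(p)\,w,\qquad f_0=\tfrac16f_3p^3+O(p^4),\quad f_1=O(p^2).$$
The integrals of $\mathcal E$ and of $\frac12q_*p^2+pw/b$ are conserved. Combining the two equations of (1) gives
$$\partial_t\Big(p+\frac w{2r_*}\Big)=\frac1{q_*}\,\partial_x\,\delta_p\mathcal E, \tag{19}$$
where the variational derivative is taken at fixed $w$. We pass to the scaled variables of the statement and write
$$p=-\frac\eta{f_3}V,\qquad w=\eta^{3/2}Z,\qquad p+\frac w{2r_*}=-\frac\eta{f_3}Y .$$

*A priori bounds.* As long as $\eta\|V\|_{L^\infty}$ and $\eta\|Z\|^2$ are small, the two conservation laws give
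$$\|V\|\le C,\qquad\varepsilon^2\|V_x\|^2+\|Z\|^2\le C\varepsilon^{-1/2}+C\int|V|^3\le C\varepsilon^{-1/2}+C\|V_x\|^{1/2}.$$
Hence
$$\|V_x\|\le C\varepsilon^{-4/3},\qquad\|V\|_{L^\infty}+\|Z\|^2\le C\varepsilon^{-2/3}.$$
The number $\varrho:=\eta^{1/2}\varepsilon^{-1/3}$ tends to zero. By continuity, these bounds hold on $[0,T]$. Moreover $\|Y-V\|\le C\varrho$, and the expansion of $\mathbf U_j$ in the statement follows.

*Reduction to (2).* Equation (19) becomes
$$Y_t+\partial_x\big(\tfrac12V^2+\varepsilon^2V_{xx}\big)=\partial_xR_0+\partial_x^2R_1,$$
where
$$|R_0|\le C\big(\eta\varepsilon^2V_x^2+\eta|V|^3+\eta^{1/2}|VZ|+\eta Z^2\big),\qquad|R_1|\le C\eta\varepsilon^2|VV_x| .$$
So $\|R_0\|_{L^1}\le C\varrho$ and $\|R_1\|\le C\eta$.

Denote by a subscript $s$ the mollification in $x$ at scale $s=\varepsilon^{5/2}$. Then $v:=Y_s$ solves (2) with $F=\partial_xG$, where
$$G=(R_0)_s+\partial_x(R_1)_s+\varepsilon^2\partial_x^2(Y-V)_s+\tfrac12\big((Y_s)^2-(V_s)^2\big)+\tfrac12\big((V_s)^2-(V^2)_s\big).$$
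The last term is bounded in $L^2$ by $Cs^{3/2}\|V_x\|^2$. Since $\varrho\le\varepsilon^{25/6}$,
$$\|F\|_\varepsilon\le\frac{\|G\|}\varepsilon\le\frac C\varepsilon\Big(\frac\varrho{s^{1/2}}+\frac\eta s+\frac{\varepsilon^2\varrho}{s^2}+\frac{s^{3/2}}{\varepsilon^{8/3}}\Big)\le C\varepsilon^{1/12}.$$
Also $\|v-V\|\le C(\varrho+s\varepsilon^{-4/3})\to0$. Thus $v$ and $\tilde v$ satisfy Assumption 1, and the conclusions pass from $v$ to $V$.

In the scalar case with constant $\kappa$, the function $V$ itself solves (2) with $F=\partial_xR_0$. Here $|R_0|\le C\eta|V|^3$, so $\|F\|_\varepsilon\le C\eta\,\varepsilon^{-7/3}$. ∎

**Remark 2.** The zone of oscillations contains of the order of $1/\varepsilon$ waves. Theorem 3 thus reaches $\eta^{-1/9}$ oscillations and times of order $\eta^{-3/2-1/9}$. For generalized KdV equations it reaches $o(\eta^{-3/7})$ oscillations. There the a priori $H^1$ bound also shows that the solutions exist globally. The data may be box-shaped, with steps smoothed at the dispersive scale. We do not claim that the exponents are optimal.

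### 5.2 Weak viscosity

We finally consider
$$\partial_tv+v\,\partial_xv+\varepsilon^2\partial_x^3v=\nu\,\partial_x^2v . \tag{20}$$
For $W\in\mathcal T(\Sigma)$, the spatial mean of $W^2$ depends only on $\Sigma$. We denote it by $\langle W^2\rangle_\Sigma$.

**Theorem 4.** *Let $\varepsilon_j\to0$, and let $v_j$ solve (20) with $\nu=\nu_j\ge0$ and with data in $H^\infty$ that are bounded in $L^2$.*

1. *If $\nu_j=o(\varepsilon_j^2)$, then the conclusions of Theorems 1 and 2 hold with respect to any sequence $\tilde v_j$ of smooth KdV solutions with $\|\tilde v_j(0)-v_j(0)\|\to0$.*
2. *Conversely, assume that $v_j(0)\to v_0$ in $L^2$ and that $(v_j)$ is $\Sigma$-modulated on $(0,T)\times\mathbb R$. Assume that $\Sigma$ has a gap on a set of positive measure, and that $\int\langle W^2\rangle_{\Sigma(t,x)}\,dx=\|v_0\|^2$ for almost every $t$. Then $\nu_j=o(\varepsilon_j^2)$.*

The last hypothesis in item 2 is the conservation of the impulse by Whitham's equations. So no larger viscosity is compatible with the inviscid dispersive shock.

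*Proof.* Both parts rest on the identity
$$\|v(t)\|^2+2\nu\int_0^t\|v_x\|^2=\|v(0)\|^2 .$$

1. It gives the uniform $L^2$ bound, and also
$$\int_0^T\|\nu v_{xx}\|_\varepsilon\,dt\le\frac\nu h\int_0^T\|v_x\|\,dt\le\frac{M\sqrt{\nu T}}\varepsilon\longrightarrow0 .$$
So Assumption 1 holds.

2. Choose $t_1<T$ such that $\Sigma$ has a gap on a subset of $(0,t_1)\times\mathbb R$ of positive measure. We have
$$\|v\|^2=\int\!\!\int_0^1(W^{t,x})^2\,d\xi\,dx,\qquad h^2\|v_x\|^2=\int\!\!\int_0^1(\partial_\xi W^{t,x})^2\,d\xi\,dx .$$
The inner integrals are lower semicontinuous functions of the profile. The Young measures of Section 4.4 are translation invariant and carried by $\mathcal T(\Sigma)$. This torus contains no constant when $\Sigma$ has a gap. Hence
$$\liminf\int_{t_1}^T\|v\|^2\,dt\ge(T-t_1)\|v_0\|^2,\qquad\liminf\,\varepsilon^2\int_0^{t_1}\|v_x\|^2\,dt>0 .$$
By the energy identity, the first inequality forces $\nu\int_0^{t_1}\|v_x\|^2\to0$. The second then gives $\nu/\varepsilon^2\to0$. ∎
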